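\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\G}{\mathcal{G}}
\newcommand{\hp}{h_{\mathrm{p},\delta}}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\real}{Re}
\DeclareMathOperator{\imag}{Im}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\title{Fractional Moments and the Talbot Effect\\ for the Cubic Schr\"odinger Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kumar, Ponce-Vanegas and Vega showed that the fluctuations of the fractional moments of the free evolution of the Dirac comb form a multifractal measure carried by the rational times. They asked what happens in the non-linear setting. We answer this for the cubic equation, for every value of the coupling constant $\kappa$. If $\kappa>-\pi^2/4$, the fluctuations converge to the linear measure multiplied by $2\kappa^{-1}\log\cosh\sqrt\kappa$. Otherwise their total variation diverges. We also prove the Talbot effect for the non-linear evolution of the comb, and deduce that rounded regular polygons, moved by the binormal flow, converge to the conjectured skew polygons at rational times.
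\end{abstract}

\section{Introduction}

We study the dispersion of solutions to the cubic Schr\"odinger equation
\begin{equation}\label{eq:NLS}
\partial_t u=\frac i2\hbar\,\big(\partial_x^2u-2\kappa|u|^2u\big),\qquad \hbar:=\frac1{2\pi},
\end{equation}
when the initial datum approaches the Dirac comb $F_D:=\sum_{n\in\Z}\delta_n$. The equation is defocusing for $\kappa>0$, linear for $\kappa=0$ and focusing for $\kappa<0$. Let $u_\eps$ be the global, smooth, $1$-periodic solution with datum
\[
F_\eps(x):=\sum_{n\in\Z}\eps^{-1}\phi\Big(\frac{x-n}\eps\Big),\qquad \phi(x):=e^{-\pi x^2}.
\]
The coupling $\kappa$ is fixed and the datum is not normalized, so the mass per period grows like $1/\eps$.

Following Kumar, Ponce-Vanegas and Vega \cite{KPV}, we measure dispersion by the moment $\int|x|^{2\delta}|u(x,t)|^2dx$, with $0<\delta<1$. For a periodic solution one has to cut off this integral and subtract a divergent constant (Lemma~\ref{lem:renorm}). The remainder is
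\begin{equation}\label{eq:hp}
\hp[u_\eps](t):=-2b_\delta\sum_{l\ne0}\frac{\rho_l(t)}{|l|^{1+2\delta}},\qquad
\rho_l(t):=\int_0^1e^{-2\pi ilx}|u_\eps(x,t)|^2\,dx,
\end{equation}
where $b_\delta:=\Gamma(\frac12+\delta)/(2\pi^{\frac12+2\delta}|\Gamma(-\delta)|)$. For $\kappa=0$ this is the functional of \cite{KPV}, up to a constant factor that depends on their cutoff.

Their central result on the comb, Theorem~3 of \cite{KPV}, says that for $\kappa=0$ the limit of \eqref{eq:hp} in the sense of distributions is
\begin{equation}\label{eq:linear}
\hp[F_D]:=-2b_\delta\sum_{l\ne0}\frac1{|l|^{2+2\delta}}\sum_{n\in\Z}(-1)^{ln}\delta_{n/l}.
\end{equation}
(Their formula is obtained by collecting equal fractions and dilating time by $2$.) They also proved that the primitive of \eqref{eq:linear} has the spectrum of singularities $d(r)=r/(1+\delta)$, $0\le r\le1+\delta$. Later, Kumar, Ponce-Vanegas, Roncal and Vega \cite{KPRV} verified the Frisch--Parisi formalism for this primitive, and Canto, Schiavone and Vega \cite{CSV} found the same fluctuations for the Helmholtz equation. All these results are linear. The non-linear problem is Question~2 of \cite{KPV}, and it is raised again in \cite{KPRV}. Our main theorem solves it.

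\begin{theorem}\label{thm:main}
Let $0<\delta<1$ and $\kappa\in\R$.
\begin{itemize}
\item[(i)] If $\kappa>-\pi^2/4$, then $\hp[u_\eps]$ stays bounded in $L^1_{\rm loc}(\R)$ as $\eps\to0$, and
\begin{equation}\label{eq:main}
\hp[u_\eps]\rightharpoonup\gamma(\kappa)\,\hp[F_D],\qquad \gamma(\kappa):=\frac{2\log\cosh\sqrt\kappa}{\kappa}.
\end{equation}
The convergence holds against every bounded Borel function that has compact support and is continuous at the rationals.
\item[(ii)] If $\kappa\le-\pi^2/4$, then $\int_{-T}^T|\hp[u_\eps]|\,dt\to\infty$ for every $T>0$. In particular, no subsequence converges weakly as measures.
\end{itemize}
\end{theorem}

Here $\gamma(0):=1$, and $\cosh\sqrt\kappa=\cos\sqrt{|\kappa|}$ for $\kappa<0$. Since $\gamma(\kappa)>0$, the multifractal results of \cite{KPV,KPRV} hold unchanged for the non-linear limit.

The difficulty is that $F_D$ is critical for the scaling of \eqref{eq:NLS}. Its Fourier coefficients lie only in $\ell^\infty$, while well-posedness of the renormalized equation is known in $\ell^p$ for $p<\infty$ \cite{OW}. Non-linear Talbot effects have been proved for periodic data of bounded variation \cite{ET}, and for sums of Dirac deltas with decaying weights \cite{BV}; see also \cite{BrV}. The survey \cite{BVs} describes the comb itself as out of reach; see \cite{DMV} for a more recent account of the subject.

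De la Hoz and Vega \cite{HV} observed that the comb is fixed by the Galilean symmetry
\[
\G u(x,t):=e^{2\pi ix-\pi it}u(x-t,t).
\]
\emph{Assuming uniqueness}, they inferred that $\G u=u$, and derived the Talbot effect from this identity. We prove a quantitative form of the identity with no such assumption.

\begin{theorem}\label{thm:galilean}
Let $\kappa>-\pi^2/4$, let $T>0$, and let $N\ge1$ be an integer. For $|t|\le T$, $l\ne0$ and $\eps\ll1$,
\begin{align}
\|(\G-1)^Nu_\eps(\cdot,t)\|_\infty&\le C\eps^{N-1},\label{eq:gal1}\\
|\sin\pi lt|^N|\rho_l(t)|&\le C|l|\,\eps^{N-1},\label{eq:gal2}
\end{align}
where $C$ depends only on $\kappa$, $N$ and $T$.
\end{theorem}

Let $t=p/q$ be in lowest terms. At this time $\G^q$ is multiplication by $(-1)^{pq}e^{2\pi iqx}$, and $\|(\G^q-1)^Nu\|_\infty\le q^N\|(\G-1)^Nu\|_\infty$. Thus \eqref{eq:gal1} contains the Talbot effect:
\begin{equation}\label{eq:talbot}
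|u_\eps(x,p/q)|\le \frac{C\eps^{N-1}}{\operatorname{dist}(x,\Lambda_{p/q})^{N}},\qquad \Lambda_{p/q}:=\frac p2+\frac1q\Z.
\end{equation}
For comparison, the linear evolution of $F_D$ at that time is $q^{-1/2}\sum_{x\in\Lambda_{p/q}}e^{i\theta_x}\delta_x$, where the $\theta_x$ are arguments of Gauss sums.

The interest in the comb comes largely from vortex filaments. Hasimoto's transformation \cite{Ha} relates the focusing equation to the binormal flow $X_t=\frac\hbar2X_x\wedge X_{xx}$, and the comb corresponds to a regular polygon. The simulations in \cite{JS,HV} and the uniqueness argument in \cite{HV} predict skew polygons at rational times. The angle of these candidate polygons was conjectured in \cite{HV} and computed in \cite{CH}. We show that the flow does produce them.

\begin{theorem}\label{thm:polygon}
Let $K\ge3$ be an integer. Let $X_\eps$ be the binormal flow of the closed plane curve with curvature $\frac{2\pi}KF_\eps$, whose initial position and frame at $x=-\frac12$ are fixed. For every $t\in\R$, the curves $X_\eps(\cdot,t)$ converge uniformly as $\eps\to0$.

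For $t=p/q$ the limit is a polygon with $Kq$ equal sides and vertices at $x\in\Lambda_{p/q}$. In a suitable parallel normal frame $(e_1,e_2)$, the tangent turns at the vertex $x$ towards $\cos\theta_x\,e_1+\sin\theta_x\,e_2$, through the angle $\alpha$ given by
\[
\cos(\alpha/2)=\cos^{1/q}(\pi/K).
\]
\end{theorem}

The proofs of Theorems~\ref{thm:main}(i), \ref{thm:galilean} and \ref{thm:polygon} use only that $\phi$ is a non-negative Schwartz function with $\int\phi=1$. The limits do not depend on $\phi$.

Our method uses the Lax pair of Zakharov and Shabat \cite{ZS}. We describe $u_\eps(x,t)$ by a factorization problem whose data are determined by the initial monodromy matrix. Such descriptions of non-decaying solutions are known; see \cite{FL,MN,KWXZ}. What we need is a formulation whose data change by $O(\eps)$ under $\G$, together with a stability estimate that is uniform in $\eps$. The estimate combines the positivity behind Zhou's vanishing lemma \cite{Zh} with an argument of Logvinenko--Sereda type. The threshold $\sqrt{|\kappa|}=\pi/2$ is the one found by Klaus and Shaw \cite{KS} for a single bump to contain a soliton.

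\medskip
\noindent\textbf{Structure of the paper:}
\begin{itemize}
\item Section~\ref{sec:periodic} justifies the definition \eqref{eq:hp}, and Section~\ref{sec:lax} collects the facts we need about the Lax pair.
\item Section~\ref{sec:galilean} contains the stability estimate and the proof of Theorem~\ref{thm:galilean}.
\item Section~\ref{sec:comb} contains the proofs of Theorems~\ref{thm:main} and \ref{thm:polygon}.
\end{itemize}

We leave two questions open.
\begin{enumerate}
\item For $\kappa<-\pi^2/4$, is there a limit once the contribution of the solitons is removed?
\item What happens if the cutoff of Lemma~\ref{lem:renorm} is removed while $\eps\to0$?
\end{enumerate}

\subsection*{Notation}
\begin{itemize}
\item Implicit constants may depend on $\kappa$, $\phi$, $T$ and on the integers $N$, $L$ below. They do not depend on $\eps$ unless we say so. Norms $\|\cdot\|_p$ of periodic functions are taken over one period, and $\langle x\rangle:=(1+x^2)^{1/2}$.
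\item Spectral parameters are written $z=\lambda+iy$ and $\zeta=\xi+i\eta$.
\item $\sigma_3:=\diag(1,-1)$. For a matrix $A$ we write $\real A:=(A+A^*)/2$ and $A^{-*}:=(A^*)^{-1}$.
\end{itemize}

\section{Periodic Data}\label{sec:periodic}

Let $\psi$ be a real Schwartz function with $\psi(0)=1$ and $\hat\psi$ compactly supported. One may cut off either the weight or the datum. The second choice is the one made in \cite{KPV}, where the background is shown to be constant for $\delta<\frac12$. In that range both choices give the same result, also for \eqref{eq:NLS}.

\begin{lemma}\label{lem:renorm}
Fix $\eps$, $\kappa$ and $t$, and set $B_R:=R^{1+2\delta}\|F_\eps\|_2^2\int|x|^{2\delta}\psi^2dx$. As $R\to\infty$,
\[
\int_\R|x|^{2\delta}\psi(x/R)^2|u_\eps(x,t)|^2\,dx=B_R+\hp[u_\eps](t)+o(1).
\]
If $\delta<\frac12$, the same expansion holds for $\int_\R|x|^{2\delta}|u^R(x,t)|^2dx$, where $u^R$ solves \eqref{eq:NLS} on $\R$ with datum $\psi(x/R)F_\eps(x)$.
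\end{lemma}

\begin{proof}
In this proof constants depend on $\eps$. Away from the origin, the Fourier transform of $|x|^{2\delta}$ is $-2b_\delta|\xi|^{-1-2\delta}$. The cutoff convolves it with a compactly supported approximate identity. Expanding $|u_\eps|^2$ in Fourier series gives the first claim.

Let $u(x,t;r)$ be the periodic solution with datum $rF_\eps$, which is smooth in all its variables. The function $u(x,t;\psi(x/R))$ has bounded derivatives and solves \eqref{eq:NLS} up to an error $O(R^{-1/2})$ in $H^2(\R)$. By Gronwall's inequality it differs from $u^R$ by $O(R^{-1/2})$ in $H^2(\R)$, for bounded times. Hence $(u^R,u^R_x)\to(u_\eps,\partial_xu_\eps)$ boundedly and locally uniformly.

Split $|x|^{2\delta}=w_0+w$, where $w_0$ has compact support and $w$ is smooth. The part $w_0$ passes to the limit in both integrals. For $w$ we use the virial identity
\[
16\pi^2\frac{d^2}{dt^2}\int w|u|^2=\int w''\big(4|u_x|^2+2\kappa|u|^4\big)-w''''|u|^2 .
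\]
We apply it to $u^R$ with the weight $w$, and to $u_\eps$ with the weight $w\psi(\cdot/R)^2$. For $\delta<\frac12$, the second and fourth derivatives of the latter weight tend in $L^1$ to those of $w$, so the two right sides have the same limit. At $t=0$ the two integrals are equal, and their derivatives vanish because the data are real. The second claim follows.
\end{proof}

If $\kappa=0$, then $\hat u_\eps(k,t)=\hat\phi(\eps k)e^{-\pi ik^2t}$. Theorem~\ref{thm:galilean} then follows by summation by parts, and Lemma~\ref{lem:profile} below is the convergence of a Riemann sum, with $|\hat\phi|^2$ in place of $\nu/|\kappa|$. So from now on $\kappa\ne0$, and we put
\[
c:=\sqrt{|\kappa|},\qquad\sigma:=\operatorname{sgn}\kappa,\qquad v:=cu_\eps .
\]
Conservation of mass and energy and the Gagliardo--Nirenberg inequality give, for all $\kappa$ and $t$,
\begin{equation}\label{eq:energy}
\|v\|_2\lesssim\eps^{-1/2},\qquad\|v_x\|_2\lesssim\eps^{-3/2},\qquad\|v\|_\infty\lesssim\eps^{-1}.
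\end{equation}
The same bounds hold for the solutions $\G^kv=e^{2\pi ikx-\pi ik^2t}v(x-kt,t)$, $k=0,\dots,N$.

\section{The Lax Pair}\label{sec:lax}

The equation for $v$ is the compatibility condition of $\Psi_x=U\Psi$ and $\Psi_t=V\Psi$, where
\[
Q:=\begin{pmatrix}0&v\\\sigma\bar v&0\end{pmatrix},\qquad U:=-i\pi z\sigma_3+Q,\qquad V:=\frac z2U-\frac i{4\pi}(Q_x+Q^2)\sigma_3 .
\]
We normalize $\Psi(-\frac12,0,z)=I$. Then $\Psi$ is entire in $z$ and $\det\Psi=1$. With $M(z):=\Psi(\frac12,0,z)$ and $J:=\diag(1,-\sigma)$, we have
\begin{equation}\label{eq:sym}
\Psi(x+1,t,z)=\Psi(x,t,z)M(z),\qquad\Psi(x,t,\bar z)^*J\Psi(x,t,z)=J .
\end{equation}
In particular, the transfer matrix over any period, at any time, is conjugate to $M$.

If $\varphi_x=U\varphi$, the slope $m=\varphi_2/\varphi_1$ satisfies
\begin{equation}\label{eq:riccati}
m_x=2\pi izm+\sigma\bar v-vm^2,\qquad(\log\varphi_1)_x=-i\pi z+vm .
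\end{equation}
Put $r:=\arctan|m|$ if $\sigma=-1$, and $r:=\operatorname{artanh}|m|$ if $\sigma=1$ and $|m|<1$. Then
\begin{equation}\label{eq:r}
r_x\le|v|-2\pi y\,\frac{|m|}{1-\sigma|m|^2}.
\end{equation}
The inverse slope $\tilde m=\varphi_1/\varphi_2$ obeys the same inequality with $x$ reversed.

\subsection*{Large $y$}
Let $R_zg(x):=\int_0^\infty e^{2\pi izs}g(x-s)\,ds$. If $y\ge\|v(\cdot,t)\|_\infty$, the contraction principle gives a periodic solution of \eqref{eq:riccati} with
\begin{equation}\label{eq:small}
m=R_z(\sigma\bar v-vm^2),\qquad\|m\|_\infty\le\|v\|_\infty/(\pi y).
\end{equation}
The corresponding eigenvalue of $M$ is $\exp(-i\pi z+\int_0^1vm)$. Its modulus exceeds $1$, so $m$ is the slope of the growing Floquet solution. We have $R_zg=\frac i{2\pi z}(g-R_zg_x)$. Hence, for $|z|\simeq y\gg1/\eps$, \eqref{eq:energy} gives
\begin{equation}\label{eq:large}
\Big\|zm-\frac{i\sigma\bar v}{2\pi}\Big\|_\infty\lesssim\eps^{-3/2}y^{-1/2},\qquad
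\Big\|zm-\frac{i\sigma\bar v}{2\pi}\Big\|_2\lesssim\eps^{-3/2}y^{-1}.
\end{equation}
For the decaying Floquet solution, $z\tilde m-v/(2\pi i)$ satisfies the same bounds.

\subsection*{One bump}
For a potential $\mathsf v\in L^1(\R)$ and $\xi\in\R$, let $\mathsf S[\mathsf v](\xi)$ be the transfer matrix from $-\infty$ to $\infty$ of
\begin{equation}\label{eq:inter}
Z_x=e^{i\pi\xi x\sigma_3}Qe^{-i\pi\xi x\sigma_3}Z .
\end{equation}
We use the following standard facts; see \cite[Part One, Ch.~I]{FT}. The entry $a[\mathsf v]:=\mathsf S_{11}$ extends holomorphically to the upper half-plane, is continuous in its closure, and tends to $1$ at infinity. On $\R$ we have $\mathsf S_{22}=\bar{\mathsf S}_{11}$, $\mathsf S_{12}=\sigma\bar{\mathsf S}_{21}$ and $\det\mathsf S=1$. If $\mathsf v$ is a Schwartz function, so is $\mathsf S_{21}$.

We write $\mathsf S$ and $a$ for the data of $c\phi$. At $\xi=0$ the system \eqref{eq:inter} can be integrated explicitly, and $a(0)=\cosh\sqrt\kappa$.

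Suppose that $\kappa>-\pi^2/4$. For $\eta\ge0$, start \eqref{eq:riccati} with $m(-\infty)=0$. By \eqref{eq:r} we have $r\le c$, so $m$ stays bounded and $a(\zeta)=\exp\int c\phi m\ne0$. Therefore
\begin{equation}\label{eq:disp}
a(\zeta)=\exp\Big(\frac\sigma{2\pi i}\int_\R\frac{\nu(s)\,ds}{s-\zeta}\Big),\qquad\nu:=\sigma\log|a|^2\in\mathcal S(\R),\qquad\nu(0)=|\kappa|\gamma(\kappa).
\end{equation}
The Cauchy transform of a Schwartz function is a symbol of order $-1$, so
\begin{equation}\label{eq:symbol}
|\partial_\xi^j(\mathsf S-I)|\lesssim_j\langle\xi\rangle^{-1-j}.
\end{equation}

\begin{lemma}\label{lem:bumps}
Suppose that a potential on $[x_0,x]$ differs by $o(1)$ in $L^1$ from a finite sum $\sum_j\eps^{-1}\mathsf v_j((\cdot-x_j)/\eps)$, where $\mathsf v_j\in L^1(\R)$ and the $x_j$ are distinct interior points. Let $z=\zeta/\eps$. Then its transfer matrix, multiplied by $e^{i\pi z(x-x_0)}$, tends to $\diag(\prod_ja[\mathsf v_j](\zeta),0)$ locally uniformly in $\eta>0$.
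\end{lemma}

\begin{proof}
The product solves a system with matrix $\diag(0,2\pi iz)+Q$, whose free propagator is a contraction. Hence it is Lipschitz in the potential on bounded sets of $L^1$, uniformly in $z$. We may thus assume that there is no error and that the $\mathsf v_j$ have compact support. Each bump then contributes a fixed matrix with first entry $a[\mathsf v_j](\zeta)$, and each gap contributes $\diag(1,o(1))$.
\end{proof}

In particular, for every $\kappa$, the two eigenvalues of $e^{i\pi z}M(z)$ tend to $a(\zeta)$ and $0$.

\subsection*{The initial monodromy}
From here until the end of Section~\ref{sec:galilean} we assume $\kappa>-\pi^2/4$. For real $k\in[0,N]$, let $M=M_k$ be the transfer matrix of $ce^{2\pi ikx}F_\eps$ over $[-\frac12,\frac12]$. For integer $k$ this is the monodromy of $\G^kv$, and $\Psi$ will then refer to that solution. We usually omit the index $k$.

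\begin{lemma}\label{lem:floquet}
There is $Y>0$ such that, for $\eps\ll1$ and $y>Y$,
\[
MW=We^{(\beta-i\pi z)\sigma_3},\qquad W=(1-m_0\tilde m_0)^{-1/2}\begin{pmatrix}1&\tilde m_0\\m_0&1\end{pmatrix}.
\]
Here $m_0$, $\tilde m_0$ and $\beta$ are holomorphic in $z$ and continuous in $k$, and
\[
|m_0|,|\tilde m_0|\le\tfrac12,\qquad|\beta|\lesssim\min\{1,(\eps y)^{-1}\},\qquad|e^{\beta-i\pi z}|\ge2 .
\]
For integer $k$, the matrix $\Psi(x,0,z)We^{(i\pi z-\beta)(x+\frac12)\sigma_3}$ is periodic in $x$ and uniformly bounded.
\end{lemma}

\begin{proof}
The potential has $L^1$ norm $c$. Fix $0<r_0\le\frac14$, with $c+r_0<\pi/2$ in the focusing case. If $r(-\frac12)\le r_0$, then \eqref{eq:r} gives $r\le c+r_0$ on the whole period. Hence $m$ is bounded and $r_x\le cF_\eps-c_0yr$ for some $c_0>0$. It follows that
\[
r(\tfrac12)\le(r_0+c)e^{-c_0y/4}+c\int_{1/4}^{1/2}F_\eps\le r_0/2
\]
when $y$ is large and $\eps$ is small.

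Thus the period map sends a disc into a smaller concentric disc. It has a unique fixed point $m_0$ there, which is holomorphic in $z$. Let $m$ be the corresponding solution and put $\beta:=\int_{-1/2}^{1/2}vm$. Then $|\beta|\lesssim1$. At a maximum of $r$ we have $c_0yr\le c\|F_\eps\|_\infty$, so also $|\beta|\lesssim(\eps y)^{-1}$. Reversing $x$ gives $\tilde m_0$. The remaining claims follow from the second equation in \eqref{eq:riccati} and its analogue for $\varphi_2$, after enlarging $Y$.
\end{proof}

Let $\mathbb S:=\{|y|<Y+6\}$. For a large integer $L$ we define
\[
\omega_j(\lambda):=\eps^j\langle\eps\lambda\rangle^{-\min\{j+1,2\}}+\eps^L,\qquad0\le j\le N .
\]

\begin{lemma}\label{lem:slow}
In $\mathbb S$ we have $|\partial_k^j(M-e^{-i\pi z\sigma_3})|\lesssim\omega_j$. In $\mathbb S\cap\{y>Y\}$ we have $|\partial_k^j(W-I)|+|\partial_k^j\beta|\lesssim\omega_j$.
\end{lemma}

\begin{proof}
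Let $S(z)$ be the transfer matrix of \eqref{eq:inter} over $[-\frac12,\frac12]$, with potential $cF_\eps$ and with $z$ in place of $\xi$. Then
\[
M_k(z)=e^{-i\pi z\sigma_3/2}S(z+k)e^{-i\pi z\sigma_3/2}.
\]
Since $\int_{-1/2}^{1/2}|x|^jF_\eps\lesssim_j\eps^j$, the Volterra series gives $|\partial_z^jS|\lesssim_j\eps^j$ in $\mathbb S$, for all $j$. It also shows that on the real line $S(\lambda)-\mathsf S(\eps\lambda)$ and its derivatives are $O(\eps^L)$. Taylor's formula of order $L$ in $y$, together with \eqref{eq:symbol}, proves the first claim.

For $Y<y<Y+6$, Lemma~\ref{lem:floquet} places $M$ and $e^{-i\pi z\sigma_3}$ in a fixed compact set of matrices. Near this set, $W$ and the larger eigenvalue are smooth functions of the matrix. The chain rule gives all the remaining bounds except the one for $\beta$ with $j=0$.

For that bound we may assume that $\eps|\lambda|$ is large. Integration by parts shows that the integral of $F_\eps e^{\pm2\pi i(z+k)x}$ over any subinterval of the period is $O(\langle\eps\lambda\rangle^{-1})$. By Gronwall's inequality the solution of \eqref{eq:inter} is $I+O(\omega_0)$ on the whole period. As $m_0=O(\omega_0)$, we get $m=O(\omega_0)$, and so $\beta=O(\omega_0)$.
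\end{proof}

\section{Approximate Galilean Invariance}\label{sec:galilean}

Fix $|x|\le\frac12$ and $|t|\le T$. A wave with spectral parameter $\lambda$ that reaches $(x,t)$ has crossed about $t\lambda$ periods. This suggests covering $\C$ by the sets
\[
\Omega_n:=\{|t\lambda-n|<1,\ |y|<Y+3\}\quad(n\in\Z),\qquad\Omega_\pm:=\{\pm y>Y\},
\]
and undoing $n$ periods on $\Omega_n$. With $\vartheta:=(x+\frac12)z+tz^2/2$, we define
\[
G_n:=M^{-n}E_n,\quad E_n:=e^{i\pi(\vartheta-nz)\sigma_3},\qquad
G_+:=We^{(i\pi\vartheta-(x+\frac12+tz)\beta)\sigma_3},
\]
and $G_-(z):=JG_+(\bar z)^{-*}J$. For $i,j\in\Z\cup\{+,-\}$ let
\[
\Phi_j:=\Psi G_j,\qquad g_{ij}:=G_i^{-1}G_j,\qquad\text{so that}\quad\Phi_j=\Phi_ig_{ij}\ \text{ on }\Omega_i\cap\Omega_j .
\]
Explicitly,
\begin{equation}\label{eq:g}
g_{n+1,n}=E_n^{-1}e^{i\pi z\sigma_3}ME_n,\qquad
g_{n,+}=E_n^{-1}WE_n\,e^{-(x+\frac12+tz-n)\beta\sigma_3}.
\end{equation}
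We have $\imag(\vartheta-nz)=y(x+\frac12+t\lambda-n)$. Hence all the factors in \eqref{eq:g}, and their inverses, are uniformly bounded when $z\in\mathbb S$ and $|t\lambda-n|\lesssim1$. Let $\Delta$ denote the forward difference in $k$. Lemma~\ref{lem:slow} gives, for $i\ne j$,
\begin{equation}\label{eq:dg}
|\Delta^r(g_{ij}-I)|\lesssim\omega_r\quad\text{on }\Omega_i\cap\Omega_j .
\end{equation}

The next lemma is only qualitative.

\begin{lemma}\label{lem:bounded}
For each $\eps$ and each integer $k$, we have $\sup_j\sup_{\Omega_j}|\Phi_j|<\infty$.
\end{lemma}

\begin{proof}
Here constants may depend on $\eps$. Along the segment $s\mapsto(x+\lambda(t-s),s)$, the matrix $\Psi$ evolves with generator
\begin{equation}\label{eq:line}
V-\lambda U=-\frac{\bar z}2U-\frac i{4\pi}(Q_x+Q^2)\sigma_3 .
\end{equation}
For large $|z|$ let $P:=I+\sigma_3Q/(2\pi iz)$. Then $P^{-1}UP=-i\pi z\sigma_3+O(1/|z|)$ and $dP/ds=O(1)$. So $P^{-1}\Psi$ evolves with generator $\frac{i\pi}2|z|^2\sigma_3+O(1)$, whose main term is anti-Hermitian. Consequently $\Psi(x,t,z)\Psi(x+t\lambda,0,z)^{-1}$ is bounded on $\C$.

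It remains to bound $\Psi(x+t\lambda,0,z)G_j$. On $\Omega_n$ it equals $\Psi(x+t\lambda-n,0,z)E_n$, which is bounded. On $\Omega_+$ it is the periodic matrix of Lemma~\ref{lem:floquet} times
\[
\exp\big(-it(\tfrac\pi2|z|^2+y\beta)\sigma_3\big),
\]
and $y\beta$ is bounded. The set $\Omega_-$ follows from \eqref{eq:sym}.
\end{proof}

\subsection{The stability estimate}

We call a family $f=(f_j)$ of holomorphic matrix functions on the sets $\Omega_j$ \emph{admissible} if $f_\pm$ belongs to the Hardy space $H^2(\{\pm y>Y+2\})$ and
\[
\|f\|^2:=\sum_j\|f_j\|^2_{L^2(\Omega_j\cap\mathbb S)}<\infty .
\]
For $d=(d_{ij})$ we put $\|d\|^2:=\sum_{i\ne j}\|d_{ij}\|^2_{L^2(\Omega_i\cap\Omega_j)}$.

We also fix a smooth partition of unity $\chi_j\ge0$ subordinate to the cover. We take it independent of $k$ and $\eps$, with $|\nabla\chi_j|\lesssim1$ and with $\chi_\pm=1$ for $\pm y\ge Y+2$.

\begin{lemma}\label{lem:stability}
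If $f$ is admissible and $d_{ij}:=f_j-f_ig_{ij}$, then $\|f\|\lesssim\|d\|$.
\end{lemma}

\begin{proof}
We treat each row separately, so the $f_j$ are row vectors. Let $F:=\sum_i\chi_if_iG_i^{-1}$. On $\Omega_j$,
\[
FG_j=f_j-\sum_i\chi_id_{ij},\qquad(\db F)G_j=-\sum_i(\db\chi_i)d_{ij}.
\]
Put $|F|_*:=|FM^{-\lfloor t\lambda\rfloor}|$, and let $\|F\|_*$ be its norm in $L^2(\mathbb S)$. By \eqref{eq:g}, $|F|_*\simeq|FG_j|$ on $\Omega_j\cap\mathbb S$, and likewise for $\db F$. Thus $\|F\|_*<\infty$, and it suffices to prove
\begin{equation}\label{eq:goal}
\|F\|_*\lesssim\|\db F\|_* .
\end{equation}

\emph{Step 1: a positive form.} We construct a matrix $H(z)$ and a set $E\subset\R$ with the following properties.
\begin{itemize}
\item[(a)] $H$ is holomorphic for $y>0$, continuous for $y\ge0$, and commutes with $M$. Moreover, $G_j^{-1}HG_j$ is uniformly bounded on $\Omega_j\cap\{y>0\}$.
\item[(b)] $\real(HJ)\ge0$ on $\R$, and $\real(HJ)\gtrsim I$ on $E$.
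\item[(c)] There are $\ell_0,\ell_1\simeq1$ such that every interval of length $\ell_1$ contains a point $\lambda_0$ with $[\lambda_0-\ell_0,\lambda_0+\ell_0]\subset E$.
\end{itemize}
If $\sigma=-1$, we take $H=I$ and $E=\R$.

Let $\sigma=1$. Solutions of $\varphi_x=U\varphi$ satisfy $(\varphi^*J\varphi)_x=2\pi y|\varphi|^2$. So for $y>0$ the matrix $M$ has eigenvalues $\mu^{-1}$ and $\mu$ with $|\mu|<1$. The form $\varphi^*J\varphi$ is positive on the first eigenvector and negative on the second. Being a root of $\mu+\mu^{-1}=\tr M$, the function $\mu$ extends continuously to $\R$. We define
\[
H:=\mu(M-M^{-1}),\qquad E:=\{\lambda:|\tr M(\lambda)|\le1\}.
\]
Property (a) holds because $G_n^{-1}HG_n=E_n^{-1}HE_n$ and $G_+^{-1}HG_+=(1-\mu^2)\sigma_3$.

On $\R$ the trace is real, and $(M-M^{-1})J=MJ-(MJ)^*$ is anti-Hermitian. Where $|\tr M|\ge2$, the number $\mu$ is real, so $\real(HJ)=0$. Where $|\tr M|<2$, the eigenvectors $\varphi^{(1)},\varphi^{(2)}$ are $J$-orthogonal, and by continuity they keep their signs. Hence
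\[
HJ=(1-\mu^2)B,\qquad B:=\sum_{r=1,2}\frac{\varphi^{(r)}\varphi^{(r)*}}{|\varphi^{(r)*}J\varphi^{(r)}|}>0,\qquad\det B=1 .
\]
Here $\real(1-\mu^2)\ge0$. On $E$ we have $\real(1-\mu^2)\ge\frac32$ and $B$ is bounded. This gives (b).

For real $\lambda$, use \eqref{eq:riccati} with $m(-\frac12)=0$. It gives $\tr M=2\real M_{11}$ and $M_{11}=\exp(-i\pi\lambda+\int vm)$, where $|\int vm|\le c$. So $\tr M$ vanishes in every interval of length $1+c$. Its derivative is bounded, and (c) follows.

\emph{Step 2: the estimate on $E$.} Consider the scalar function $\Theta(z):=F(z)H(z)JF(\bar z)^*$ for $y\ge0$. Let $\bar\jmath$ be the index of the reflection of $\Omega_j$ in $\R$. By \eqref{eq:sym}, $G_{\bar\jmath}(\bar z)^*JG_j(z)=J$. Therefore
\[
\Theta=(FG_j)(z)\,(G_j^{-1}HG_j)(z)\,J\,(FG_{\bar\jmath})(\bar z)^*\quad\text{on }\Omega_j .
\]
Thus $\Theta$ is integrable on horizontal strips, and its integral over the line at height $y$ tends to $0$ as $y\to\infty$. In the same way, $\db\Theta$ is supported in $\mathbb S$ and
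\[
|\db\Theta(z)|\lesssim|\db F(z)|_*|F(\bar z)|_*+|F(z)|_*|\db F(\bar z)|_* .
\]
On $\R$ we have $MHJM^*=HJ$. So (b) gives $\real\Theta\ge0$ on $\R$ and $\real\Theta\gtrsim|F|_*^2$ on $E$. Stokes' theorem, with a cutoff in $\lambda$, yields
\begin{equation}\label{eq:onE}
\int_E|F|_*^2\,d\lambda\lesssim\|F\|_*\|\db F\|_* .
\end{equation}

\emph{Step 3: from $E$ to the strip.} Let $\mathcal R:=[-\ell_1,\ell_1]\times[-Y-5,Y+5]$, and let $\mathcal R'$ be the open rectangle obtained by moving each side outwards by $1$. For every $\tau>0$ there is $C_\tau$ such that all smooth $g$ satisfy
\begin{equation}\label{eq:local}
\int_{\mathcal R}|g|^2\le\tau\int_{\mathcal R'}|g|^2+C_\tau\Big(\int_{-\ell_0}^{\ell_0}|g|^2d\lambda+\int_{\mathcal R'}|\db g|^2\Big).
\end{equation}
Indeed, otherwise there is a sequence, normalized in $L^2(\mathcal R)$ and bounded in $L^2(\mathcal R')$, for which the bracket tends to $0$. By ellipticity it is bounded in the Sobolev space $W^{1,2}_{\rm loc}(\mathcal R')$. A subsequence converges to a non-zero holomorphic function that vanishes on a segment, which is impossible.

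Choose a point $\lambda_0$ as in (c) in each interval $[r\ell_1,(r+1)\ell_1]$, $r\in\Z$. Apply \eqref{eq:local}, translated to $\lambda_0$, to $g=FM^{-\lfloor t\lambda_0\rfloor}$, and sum. By \eqref{eq:onE},
\[
\int_{|y|\le Y+5}|F|_*^2\lesssim\tau\|F\|_*^2+C_\tau\big(\|F\|_*\|\db F\|_*+\|\db F\|_*^2\big).
\]
For $\pm y>Y+2$ we have $FG_\pm=f_\pm\in H^2$, whose $L^2$ norms on horizontal lines decrease with $|y|$. So the left side is $\gtrsim\|F\|_*^2$. Taking $\tau$ small proves \eqref{eq:goal}.
\end{proof}

We apply the lemma to the following family. For $z_0=iy_0$, with $y_0\ge Y+7$, put
\begin{equation}\label{eq:f}
f_j(z):=\frac{\Phi_+(z_0)^{-1}\Phi_j(z)-I}{z-z_0},\qquad\text{so that}\qquad d_{ij}=\frac{g_{ij}-I}{z-z_0}.
\end{equation}
By Lemma~\ref{lem:bounded}, $f_j=O(1/\langle|z|\rangle)$ for each $\eps$, so the family is admissible. Its value at $z_0$ is $f_+(z_0)=A(z_0)$, where $A:=\Phi_+^{-1}\partial_z\Phi_+$.

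\begin{lemma}\label{lem:A}
If $N\ge1$ and $y_0=\eps^{-2N-6}$, then $|z_0^2\,\Delta^NA(z_0)|\lesssim\eps^{N-1}$ at $k=0$.
\end{lemma}

\begin{proof}
Take $L=3N+6$. By \eqref{eq:dg}, $\|\Delta^rd\|\lesssim\eps^{r-1/2}/y_0$ and $|\Delta^rg_{ij}|\lesssim\eps^r$ for $r\le N$. The Leibniz rule gives
\[
\Delta^rf_j-(\Delta^rf_i)g_{ij}=\Delta^rd_{ij}+\sum_{s=1}^r\binom rs(\Delta^{r-s}f_i)_{k+s}\,\Delta^sg_{ij}.
\]
By Lemma~\ref{lem:stability} and induction on $r$, we get $\|\Delta^rf\|\lesssim\eps^{r-1/2}/y_0$ whenever $k+r\le N$.

Now apply the Cauchy--Pompeiu formula to $\sum_j\chi_jf_j$. Since $\sum_j\db\chi_j=0$ and $f_j-f_i=d_{ij}+(z-z_0)f_id_{ij}$, it reads
\[
A(z_0)=-\frac1\pi\sum_{i\ne j}\int_{\C}\chi_i\,\db\chi_j\Big[\frac{g_{ij}-I}{(z-z_0)^2}+f_id_{ij}\Big]\,d\lambda\,dy .
\]
We apply $\Delta^N$. Because $N\ge1$, the first term contributes at most a constant times
\[
\int_\R\frac{\omega_N(\lambda)}{\lambda^2+y_0^2}\,d\lambda\lesssim\frac{\eps^{N-1}}{y_0^2}+\frac{\eps^L}{y_0}\lesssim\frac{\eps^{N-1}}{y_0^2}.
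\]
The second term obeys the same bound, by the Leibniz rule and the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Recovering the solution}

\begin{proof}[Proof of Theorem~\ref{thm:galilean}]
Let $y_0=\eps^{-2N-6}$ and $|z-z_0|\le y_0/2$. Write $v_k:=\G^kv$ and $\Phi:=\Phi_+$. This matrix is periodic in $x$, has determinant $1$, and solves
\begin{equation}\label{eq:Phi}
\Phi_x=U\Phi+(i\pi z-\beta)\Phi\sigma_3,\qquad\Phi_t=V\Phi+(\tfrac{i\pi}2z^2-z\beta)\Phi\sigma_3 .
\end{equation}
Its columns are multiples of the Floquet solutions. So $m=\Phi_{21}/\Phi_{11}$ and $\tilde m=\Phi_{12}/\Phi_{22}$ satisfy \eqref{eq:large}, that is,
\[
zm=\frac{i\sigma\bar v_k}{2\pi}+O(\eps^{N+1}),\qquad z\tilde m=\frac{v_k}{2\pi i}+O(\eps^{N+1}).
\]
At $t=0$ this gives $z\beta=\frac{i\sigma}{2\pi}\|v\|_2^2+O(\eps^N)$. From \eqref{eq:Phi},
\begin{align*}
\partial_x\log\Phi_{11}&=v_km-\beta=O(\eps^N),\\
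\partial_t\log\Phi_{11}&=-\frac{i\sigma}{4\pi}|v_k|^2+\Big(\frac z2v_k+\frac i{4\pi}\partial_xv_k\Big)m-z\beta=-\frac{i\sigma}{2\pi}\|v\|_2^2+O(\eps^N),
\end{align*}
where the last error is measured in $L^1(dx)$. Also $\Phi_{11}=1+O(\eps^N)$ at $(-\frac12,0)$. Hence
\[
\Phi_{11}=e^{-i\sigma t\|v\|_2^2/(2\pi)}\big(1+O(\eps^N)\big).
\]
We have $A_{21}=\Phi_{11}^2\,\partial_zm$. Cauchy's estimate for $\partial_zm$ then gives
\[
z_0^2A_{21}(z_0)=-\frac{i\sigma}{2\pi}\,e^{-i\sigma t\|v\|_2^2/\pi}\,\bar v_k(x,t)+O(\eps^{N-1}).
\]
The phase does not depend on $k$, so Lemma~\ref{lem:A} implies \eqref{eq:gal1}.

Next, differentiating the first equation in \eqref{eq:Phi} with respect to $z$, we find
\[
\partial_xA_{11}=-i\pi(\Phi^{-1}\sigma_3\Phi)_{11}+i\pi-\beta'=-2\pi i\,\frac{m\tilde m}{1-m\tilde m}-\beta'(z).
\]
The last term does not depend on $x$. Taking the $l$-th Fourier coefficient, with $l\ne0$, we obtain
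\[
c^2e^{-2\pi iklt}\rho_l(t)=-4\pi^2\sigma l\int_{-1/2}^{1/2}z_0^2A_{11}(z_0)\,e^{-2\pi ilx}dx+O(\eps^N).
\]
Applying $\Delta^N$ and Lemma~\ref{lem:A} gives \eqref{eq:gal2}.
\end{proof}

\section{The Dirac Comb}\label{sec:comb}

\subsection{The limit of the fluctuations}

By \eqref{eq:gal2}, $\rho_l$ is concentrated within $O(\eps)$ of the times $n/l$. We now find its shape there.

\begin{lemma}\label{lem:profile}
Let $\kappa>-\pi^2/4$. For integers $l\ne0$ and $n$, and for real $s\ne0$,
\[
\lim_{\eps\to0}\eps\rho_l\Big(\frac nl+\eps s\Big)=\frac{(-1)^{ln}}{|\kappa|}\int_\R e^{2\pi ils\xi}\nu(\xi)\,d\xi .
\]
\end{lemma}

\begin{proof}
Constants may depend on $l$, $n$ and $s$. Let $t=n/l+\eps s$ and $h=l\eps s$, and write $v=v(\cdot,t)$. By \eqref{eq:gal1} with $N=1$,
\begin{equation}\label{eq:shift}
v(x)=e^{2\pi ilx-\pi il^2t}\,v(x-h)+O(1).
\end{equation}
We multiply by $\eps e^{-2\pi ilx}\bar v$ and integrate, to get
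\[
|\kappa|\,\eps\rho_l(t)=(-1)^{ln}\int e^{2\pi ils\xi}\,d\nu_\eps+O(\eps^{1/2}),\qquad\nu_\eps:=\eps\sum_k|\hat v(k)|^2\delta_{-\eps k}.
\]
By \eqref{eq:energy}, the measures $\nu_\eps$ have bounded mass and bounded second moment. It remains to show that each weak limit $\nu_*$ equals $\nu\,d\xi$.

First we show that $v$ is dispersed at this time. If $n_0|h|\le1$, the Sobolev inequality on intervals of length $|h|$ gives
\[
\sum_{j=1}^{n_0}|v(x-jh)|^2\lesssim|h|^{-1}\|v\|_2^2+|h|\,\|v_x\|_2^2\lesssim\eps^{-2}.
\]
With \eqref{eq:shift} this yields $\eps|v(x)|\lesssim n_0^{-1/2}+\eps n_0$. Hence $\eps\|v\|_\infty\to0$.

We may therefore use \eqref{eq:small} at $z=\zeta/\eps$, for any fixed $\zeta$ with $\eta>0$, and $\|m\|_\infty\to0$. Thus
\[
\int_0^1vm=\sigma\int_0^1vR_z\bar v+O\big(\|v\|_2^2\|m\|_\infty^2/y\big)=\frac\sigma{2\pi i}\int\frac{d\nu_\eps(\xi')}{\xi'-\zeta}+o(1).
\]
The exponential of the left side is the larger eigenvalue of $e^{i\pi z}M(z)$, which tends to $a(\zeta)$. By \eqref{eq:disp}, the Cauchy transforms of $\nu_*$ and $\nu\,d\xi$ differ by a constant. Both vanish at $i\infty$, so the measures agree.
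\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
Choose $N\ge2$ with $1/N<2\delta$. By \eqref{eq:energy} and \eqref{eq:gal2},
\begin{equation}\label{eq:dom}
|\rho_l(t)|\lesssim\frac1\eps\min\Big\{1,\frac{|l|\,\eps^N}{|\sin\pi lt|^N}\Big\},\qquad\text{and so}\qquad\int_{-T}^T|\rho_l|\,dt\lesssim|l|^{1/N}.
\end{equation}
Hence the series \eqref{eq:hp} converges in $L^1(-T,T)$ uniformly in $\eps$, and it suffices to treat each $l$ separately.

Let $g$ be a test function as in the statement. On each interval $|t-n/l|\le1/(2|l|)$ we substitute $t=n/l+\eps s$. By \eqref{eq:dom}, $\eps|\rho_l|\lesssim_l\langle s\rangle^{-2}$ there. Lemma~\ref{lem:profile}, dominated convergence and Fourier inversion give
\[
\int\rho_l\,g\,dt\to\frac{\nu(0)}{|\kappa|\,|l|}\sum_n(-1)^{ln}g(n/l).
\]
Since $\nu(0)=|\kappa|\gamma(\kappa)$, this proves \eqref{eq:main}.
\end{proof}

\subsection{Sharpness of the range}

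Now let $\sigma=-1$ and $c\ge\pi/2$. As $\phi$ is a Gaussian, $a$ is entire, so it has finitely many zeros in the closed upper half-plane.

There is at least one. If $c=\pi/2$, then $a(0)=0$. For $c>\pi/2$ this is due to Klaus and Shaw \cite{KS}, and we include a short argument. For $\zeta=i\eta$, the slope $m=-\tan\theta$ with $\theta(-\infty)=0$ satisfies $\theta'=c\phi-\pi\eta\sin2\theta$. If $a(i\eta)\ne0$ for all $\eta>0$, then $\theta(+\infty)\in\pi\Z$. These equilibria are attracting, so $\theta(+\infty)$ is locally constant in $\eta$. It equals $0$ for large $\eta$. For small $\eta$, however, $\theta$ passes $\pi/2$ and cannot return, a contradiction.

Let $\zeta_j=\xi_j+i\eta_j$ be the zeros with $\eta_j>0$, repeated according to multiplicity. Put $\ell:=-\log|a|^2\ge0$. For $\tau\in\R$ we define
\[
\ell_\tau(\zeta):=\frac1\pi\int_\R\frac{\eta\,e^{2\pi i\tau\xi'}\ell(\xi')}{|\zeta-\xi'|^2}\,d\xi'+\sum_je^{2\pi i\tau\xi_j}\log\Big|\frac{\zeta-\bar\zeta_j}{\zeta-\zeta_j}\Big|^2 .
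\]
The canonical factorization of $a$ says that $\ell_0=\ell$. Moreover,
\begin{equation}\label{eq:nusol}
\lim_{\eta\to\infty}\pi\eta\,\ell_\tau(i\eta)=\int e^{2\pi i\tau\xi}\,d\tilde\nu,\qquad\tilde\nu:=\ell\,d\xi+4\pi\sum_j\eta_j\delta_{\xi_j}.
\end{equation}
The finite measure $\tilde\nu$ has an atom or a logarithmic singularity, so it does not have a bounded density.

\begin{lemma}\label{lem:transport}
For $l\ne0$ and $s\in\R$, we have $|\kappa|\,\eps\rho_l(\eps s)\to\int e^{2\pi ils\xi}\,d\tilde\nu$.
\end{lemma}

\begin{proof}
Let $\mathcal D$ be the upper half-plane without the points $\zeta_j$, and let $z=\zeta/\eps$ with $\zeta$ in a compact subset of $\mathcal D$. The eigenvalues of $e^{i\pi z}M$ tend to $a(\zeta)\ne0$ and $0$. Let $\varphi(x,t)$ be the solution of the Lax system that belongs to the first one. We define the periodic density
\[
\mathsf e:=2\pi y-\partial_x\log|\varphi|^2=4\pi y\,|\varphi_2|^2/|\varphi|^2\ge0 .
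\]
Its integral over a period is independent of $t$ and tends to $\ell(\zeta)$. At $t=0$, Lemma~\ref{lem:bumps} on the intervals $[-\frac12,x]$ shows that $\mathsf e\,dx\rightharpoonup\ell(\zeta)\delta_0$. We claim that
\[
\mathsf h_\eps(\zeta):=\int_0^1e^{-2\pi ilx}\,\mathsf e(x,\eps s,\zeta)\,dx\to\ell_{ls}(\zeta).
\]

\emph{Limits are harmonic.} Since $\partial_x\log|\varphi|^2\le2\pi y$ for every solution, the matrix $e^{i\pi z}\Psi M\Psi^{-1}$ is a contraction. Its eigenvalues stay apart, so its spectral projection $\Pi(\zeta)$ onto $\C\varphi$ is holomorphic and uniformly bounded.

The Laplacian $\nabla_\zeta^2\log|\varphi|^2$ does not depend on the holomorphic normalization of $\varphi$. To compute it at $\zeta_0$ we may use $\Pi(\zeta)\varphi(\zeta_0)/|\varphi(\zeta_0)|$, which has norm $\simeq1$ on a disc $D$ of fixed radius about $\zeta_0$. Cauchy's estimates give
\[
\nabla_\zeta^2\log|\varphi|^2(\zeta_0)=4\,\frac{|\varphi_1\partial_\zeta\varphi_2-\varphi_2\partial_\zeta\varphi_1|^2}{|\varphi|^4}\lesssim\int_D\frac{|\varphi_2|^2}{|\varphi|^2}\lesssim\eps\int_D\mathsf e .
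\]
Integrating by parts in $x$, we get $|\nabla_\zeta^2\mathsf h_\eps|\lesssim|l|\eps$. So every sequence $\mathsf h_\eps$ has a subsequence that converges locally uniformly to a harmonic function $\mathsf h$ on $\mathcal D$, with $|\mathsf h|\le\ell$.

\emph{Transport.} The Hermitian part of \eqref{eq:line} is $\frac{iy}2Q$. Hence $\mathsf j:=(\partial_t-\lambda\partial_x)\log|\varphi|^2$ satisfies $|\mathsf j|\le|v|(y\mathsf e)^{1/2}$. We have $(\partial_t-\lambda\partial_x)\mathsf e=-\partial_x\mathsf j$. We take the $l$-th Fourier coefficient, integrate up to the time $\eps s$, and use \eqref{eq:energy}. In the limit,
\[
|\mathsf h(\zeta)-e^{2\pi ils\xi}\ell(\zeta)|\le C|ls|\,\big(\eta\,\ell(\zeta)\big)^{1/2},
\]
with $C$ independent of $\zeta\in\mathcal D$.

It follows that $\mathsf h-\ell_{ls}$ is $o(\log|\zeta-\zeta_j|^{-1})$ near each $\zeta_j$, so it is harmonic in the whole half-plane. It tends to $0$ at infinity and at every real point where $a\ne0$. At the real zeros of $a$ it grows at most logarithmically. By the maximum principle it vanishes, which proves the claim.

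Finally, take $\zeta=i\eta$ with $\eta$ large. Then $\pi\eta\,\mathsf e=\eps|2\pi ym|^2/(1+|m|^2)$. By \eqref{eq:small} and \eqref{eq:large}, this differs from $\eps|v|^2$ by $O(1/\eta)$ in $L^1$. We let $\eps\to0$, then $\eta\to\infty$, and use \eqref{eq:nusol}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
By Lemma~\ref{lem:transport} and the bound $\eps|\rho_l|\lesssim1$,
\[
-\eps\,\hp[u_\eps](\eps s)\to\frac{2b_\delta}{|\kappa|}\sum_{l\ne0}\frac1{|l|^{1+2\delta}}\int e^{2\pi ils\xi}\,d\tilde\nu .
\]
The limit is the Fourier transform of a finite positive measure that dominates a multiple of $\tilde\nu$. Such a measure has no bounded density, so the limit is not in $L^1(\R)$. Fatou's lemma in the variable $s$ finishes the proof.
\end{proof}

\subsection{Regular polygons}

\begin{proof}[Proof of Theorem~\ref{thm:polygon}]
Take $\sigma=-1$ and $c=\pi/K<\pi/2$. We identify $\R^3$ with the traceless Hermitian matrices, suitably oriented. Up to a fixed rigid motion, the filament is given by Sym's formula \cite{Sy},
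\[
X_\eps=\frac i\pi\,\Psi^{-1}\partial_z\Psi\big|_{z=0}.
\]
Indeed, this curve has $X_x=\Psi^{-1}\sigma_3\Psi$, $X_{xx}=2\Psi^{-1}\sigma_3Q\Psi$ and $X_t=\frac i{2\pi}\Psi^{-1}Q\Psi$. So it solves the binormal flow, $\Psi|_{z=0}$ represents a parallel frame, and $X_{xx}=2(\real v\,e_1+\imag v\,e_2)$.

\emph{Convergence.} Fix $t$ and $|x|\le\frac12$, and take $k=0$. As $\eps\to0$, $S(z)\to\mathsf S(0)$ locally uniformly. Hence $M$, $W$ and $e^\beta$ converge. So does $\beta$, because it is bounded, holomorphic, and real on the imaginary axis. Therefore the $G_j$ converge, and $g^\eps_{ij}\to g^0_{ij}$ pointwise and boundedly.

Let $f^\eps$ be the family \eqref{eq:f} with $y_0=Y+7$. By Lemma~\ref{lem:stability}, $\|f^\eps\|\lesssim1$, so a subsequence converges locally uniformly to an admissible family $f^0$. For every $\eps$, the defect of $f^\eps-f^0$ with respect to $g^\eps$ is
\[
\big(f_i^0+(z-z_0)^{-1}I\big)\,(g^\eps_{ij}-g^0_{ij}).
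\]
Its norm tends to $0$ by dominated convergence. By Lemma~\ref{lem:stability}, the whole family $f^\eps$ converges to $f^0$. Thus $\Phi_+(z_0)^{-1}\Psi(z)$ converges near $z=0$, and so $X_\eps(x,t)$ converges. By \eqref{eq:sym} this holds for all $x$. The convergence is uniform because the curves are $1$-Lipschitz and $K$-periodic.

\emph{Rational times.} Let $t=p/q$. By \eqref{eq:energy} and \eqref{eq:talbot}, for each $x\in\Lambda_{p/q}$ the profiles $s\mapsto\eps v(x+\eps s,t)$, restricted to $|s|\le1/(2q\eps)$, are precompact in $L^1(\R)$. Along a subsequence they converge to functions $\mathsf v_x$. By \eqref{eq:gal1},
\[
\mathsf v_x=e^{2\pi ix-\pi it}\,\mathsf v_{x-t}.
\]
The phases $e^{i\theta_x}$ of the linear solution satisfy the same relation, and translation by $t$ is transitive on $\Lambda_{p/q}/\Z$. Hence $\mathsf v_x=e^{i\theta_x}\mathsf v$ for a single profile $\mathsf v$.

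Constant phases do not change $a[\mathsf v]$. So Lemma~\ref{lem:bumps} and the conservation of $\tr M$ give $a[\mathsf v]^q=a$. The function $a$ is positive on the positive imaginary axis, and $a[\mathsf v]\to1$ at $i\infty$. Therefore $a[\mathsf v](0)=\cos^{1/q}(\pi/K)=\cos(\alpha/2)$.

In the limit the frame is constant between the points of $\Lambda_{p/q}$. At such a point $x$ it is multiplied by
\[
\mathsf S[\mathsf v_x](0)=\begin{pmatrix}\cos\frac\alpha2&e^{i(\theta_x+\theta_*)}\sin\frac\alpha2\\[1mm]-e^{-i(\theta_x+\theta_*)}\sin\frac\alpha2&\cos\frac\alpha2\end{pmatrix},
\]
where $\theta_*$ does not depend on $x$. A rotation of $(e_1,e_2)$ removes $\theta_*$, and we obtain the polygon in the statement.
\end{proof}

\end{document}
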